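\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Weak type versus strong type]{Weak type versus strong type for convolution operators on locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an infinite locally compact group and let $1<p<\infty$. We prove that every convolution operator of weak type $(p,p)$ on $G$ is of strong type $(p,p)$ if and only if $p=2$ and $G$ is amenable. For $p>2$ this answers a question recorded by Cowling and Fournier in 1976. In particular, there are Fourier multipliers on $\mathbb R$, $\mathbb T$ and $\mathbb Z$ of weak type $(p,p)$, $p>2$, that are unbounded on $L^p$. For $p=2$ the result is the converse of a theorem of Cowling. Our examples then have nonnegative kernels, which solves the case $p=2$ of a problem of Pytlik and Szwarc.
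\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a locally compact group with left Haar measure $|\cdot|$, let $1<p<\infty$, and let $p'=p/(p-1)$. A \emph{convolution operator} is a linear operator that commutes with right translations. It is of \emph{strong type} $(p,p)$ if it is bounded on $L^p(G)$. It is of \emph{weak type} $(p,p)$ if it is bounded from $L^p(G)$ to $L^{p,\infty}(G)$, where
$$\|g\|_{p,\infty}=\sup_{t>0}\,t\,|\{|g|>t\}|^{1/p}.$$
We determine when these two notions coincide.

\subsection*{Previous results}
For $1<p<2$, Zafran \cite{Z} constructed multipliers of weak but not strong type $(p,p)$ on the classical abelian groups. Cowling and Fournier \cite{CF} extended this to every infinite locally compact group.

For $p>2$, Cowling and Fournier \cite{CF} recorded the existence of such operators as an open question. On free groups, examples can be obtained by duality from the Lorentz space estimates for radial kernels in \cite{CMS,PS}. We know of no earlier example on an abelian group.

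For $p=2$, Cowling \cite[Theorem 5.4]{C} proved that every convolution operator of weak type $(2,2)$ on an amenable group is of strong type $(2,2)$. Szwarc \cite{S} showed that this fails on nonabelian free groups. On these groups there are examples with nonnegative radial kernels for all $1<p\le2$, and Pytlik and Szwarc \cite{PS} characterized the nonnegative radial kernels of weak type. They asked whether nonnegative examples exist on every discrete nonamenable group.

\subsection*{New results}

\begin{thm}\label{A}
Let $G$ be a locally compact group and $1<p<\infty$. Every convolution operator of weak type $(p,p)$ on $G$ is of strong type $(p,p)$ if and only if either $G$ is finite, or $p=2$ and $G$ is amenable.
\end{thm}

The ``if'' part is trivial for finite groups and is Cowling's theorem otherwise. The ``only if'' part follows from the next two theorems. We write $L^{p,q}$ for the Lorentz spaces, and
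$$N_p(T)=\|T\|_{L^p\to L^p},\qquad W_p(T)=\|T\|_{L^p\to L^{p,\infty}}.$$
Let $\lambda(x)g(y)=g(x^{-1}y)$ and $\lambda(\mu)g=\mu*g$. We abbreviate $N_p(\lambda(\mu))$ to $N_p(\mu)$, and likewise for $W_p$.

\begin{thm}\label{B}
On every nonamenable locally compact group there is a locally integrable function $f\ge0$ such that $g\mapsto f*g$ is bounded from $L^2$ to $L^{2,q}$ for all $2<q\le\infty$, but is not bounded on $L^2$.
\end{thm}

\begin{thm}\label{C}
Let $G$ be an infinite locally compact group, and let $1<p<\infty$, $p\ne2$. For each $n\ge1$ there is a finitely supported complex measure $\mu_n$ on $G$ with
\begin{equation}\label{main}
N_p(\mu_n)\ge n/32,\qquad W_p(\mu_n)\le C_p\,n^{1/p'},\qquad N_2(\mu_n)\le C_p .
\end{equation}
Moreover, there is a convolution operator on $G$ that is bounded on $L^2$ and from $L^p$ to $L^{p,q}$ for all $p<q\le\infty$, but is not bounded on $L^p$.
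\end{thm}

On an abelian group, the $L^2$ bound makes this operator a Fourier multiplier with bounded symbol. The main new case of Theorem \ref{C} is $p>2$, but the proof covers $p<2$ at no cost. Section \ref{last} gives a F{\o}lner-type characterization of amenability, and the sharp size of the gap between $N_p$ and $W_p$ on abelian groups.

The kernels in Theorem \ref{C} are not nonnegative. We do not settle whether nonnegative examples exist on every nonamenable group when $p\ne2$. The case $1<p<2$ of this is the remaining part of the question in \cite{PS}.

\subsection*{Method}
For Theorem \ref{B} we construct a convolution operator of norm one, with nonnegative kernel, all of whose outputs are almost disjoint from their translates by a fixed finite set. It comes from an exposed point of a set of matrix coefficients.

For Theorem \ref{C} we use sums of Rudin--Shapiro measures. These measures, and the interpolation argument for the upper bound, come from the work of Zafran and of Cowling and Fournier \cite{Z,CF}; compare also \cite[Theorem 4]{PS}. The new point is that $n$ such measures can be made almost extremal on a common pair of test functions. If $G$ has large abelian subgroups, we use a product construction. Otherwise we prove that $G$ contains almost free ``cubes''.

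\section{From unbounded ratios to a single operator}

Throughout, $\langle g,h\rangle=\int g\bar h$.

\begin{lemma}\label{glue}
Let $S_n$ be nonzero bounded convolution operators on $L^p(G)$ with $W_p(S_n)/N_p(S_n)\to0$. There are indices $n_j\ge8^j$ such that
$$T=\sum_{j\ge1}T_j,\qquad T_j=4^jS_{n_j}/N_p(S_{n_j}),$$
converges in the operator norm from $L^p$ to $L^{p,q}$ for each $q\in(p,\infty]$, and $T$ is not bounded on $L^p$.
\end{lemma}

\begin{proof}
We choose $n_j$, and then $g_j,h_j\in C_c(G)$, inductively. Each $h_i$ defines a bounded functional on $L^{p,\infty}$. So we can take $n_j\ge8^j$ large enough that $W_p(T_j)\le2^{-j^2}$ and $|\langle T_jg_i,h_i\rangle|\le2^{-j}$ for $i<j$. Then choose $g_j,h_j$ with $\|g_j\|_p=\|h_j\|_{p'}=1$ and $|\langle T_jg_j,h_j\rangle|\ge\frac23 4^j$.

The spaces $L^{p,q}$ are Banach spaces under equivalent norms, and
$$\|F\|_{p,q}\le C\|F\|_p^{p/q}\|F\|_{p,\infty}^{1-p/q}.$$
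Hence the series converges absolutely in each of the stated operator norms. Its sum commutes with right translations. Finally,
$$|\langle Tg_j,h_j\rangle|\ge\tfrac23 4^j-\sum_{i<j}4^i-1\ge\tfrac13 4^j-1.\qedhere$$
\end{proof}

\section{Nonamenable groups: proof of Theorem \ref{B}}

We use the classical criterion that $G$ is amenable if and only if $N_2(u)=1$ for every probability density $u\in L^1(G)$; see \cite{D,BC}. In this section, norms without a subscript are $L^2$ norms or operator norms on $L^2$. The norm of a positivity-preserving operator can be computed on nonnegative functions.

\begin{prop}\label{bottle}
Let $G$ be nonamenable, $M\ge2$ and $\delta>0$. There are $x_1,\dots,x_M\in G$ and $0\le v\in L^1(G)$ such that $V=\lambda(v)$ has norm $1$ and
$$\langle\lambda(x_i)Vg,\lambda(x_j)Vg\rangle\le\delta$$
for all $i\ne j$ and all $g\ge0$ with $\|g\|\le1$.
\end{prop}

\begin{proof}
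\emph{Step 1: a compact set of coefficients.}
Choose a probability density $u$ such that $U=\lambda(u)$ satisfies $0<\|U\|<1$. The function $u^{*k}*u$ lies in the $L^1$-closed convex hull of the left translates of $u$, and $\|U^{k+1}\|\to0$. So there are finitely supported probability measures $\nu_k$ with
\begin{equation}\label{nu}
\|\lambda(\nu_k)U\|\to0 .
\end{equation}
Let $\Gamma$ be the countable subgroup generated by their supports. For $0\le\xi\in L^2(G)$ put
$$\varphi_\xi(x)=\langle\lambda(x)U\xi,U\xi\rangle\qquad(x\in\Gamma).$$
Then $0\le\varphi_\xi(x)=\varphi_\xi(x^{-1})\le\varphi_\xi(e)\le\|\xi\|^2$. Let $\mathcal K$ be the closure of $\{\varphi_\xi:\xi\ge0,\ \|\xi\|\le1\}$ in the compact space $[0,1]^\Gamma$.

Fix a summable function $w:\Gamma\to(0,\infty)$ with $w(x)=w(x^{-1})$. Let $\langle\cdot,\cdot\rangle_w$ and $\|\cdot\|_w$ be the inner product and norm of $\ell^2(\Gamma,w)$. This norm is continuous on $\mathcal K$, so it attains its maximum at some $\varphi\in\mathcal K$. Put $\beta=\|\varphi\|_w^2$. Since $U\ne0$, we have $\beta>0$, and hence $\varphi(e)>0$. By homogeneity,
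\begin{equation}\label{max}
\|\varphi_\xi\|_w\le\sqrt\beta\,\|\xi\|^2\qquad(\xi\ge0).
\end{equation}

\emph{Step 2: an operator that singles out $\varphi$.}
Define
$$A=\beta^{-1}\sum_{x\in\Gamma}w(x)\varphi(x)\,U^*\lambda(x)U.$$
This operator is self-adjoint, and it is convolution by a nonnegative $L^1$ function. For $\xi\ge0$ we have $\langle A\xi,\xi\rangle=\beta^{-1}\langle\varphi_\xi,\varphi\rangle_w$. By \eqref{max}, and because $\varphi\in\mathcal K$, the supremum of this expression over $\xi\ge0$, $\|\xi\|\le1$ equals $1$. For arbitrary $\xi$ we have $|\langle A\xi,\xi\rangle|\le\langle A|\xi|,|\xi|\rangle$. Thus $\|A\|=1$, and $1$ belongs to the spectrum of $A$.

Expanding the square and using \eqref{max} gives, for $\xi\ge0$,
\begin{equation}\label{stable}
\big\|\varphi_\xi-\|\xi\|^2\varphi\big\|_w^2\le2\beta\|\xi\|^2\,\langle(I-A)\xi,\xi\rangle .
\end{equation}
The operators $P_n=((I+A)/2)^n$ preserve positivity. By the spectral theorem, $\|P_n\|=1$ and $\|(I-A)P_n\|\to0$. Applying \eqref{stable} to $\xi=P_ng$, we obtain for each $x\in\Gamma$
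\begin{equation}\label{peak}
\sup_{g\ge0,\ \|g\|\le1}\big|\varphi_{P_ng}(x)-\|P_ng\|^2\varphi(x)\big|\longrightarrow0\qquad(n\to\infty).
\end{equation}
The case $x=e$ shows that $\|UP_n\|^2\to\varphi(e)$.

\emph{Step 3: choice of the translates.}
For $\xi\ge0$ with $\|\xi\|\le1$,
$$\sum_{x,y}\nu_k(x)\nu_k(y)\varphi_\xi(y^{-1}x)=\|\lambda(\nu_k)U\xi\|^2\le\|\lambda(\nu_k)U\|^2 .$$
The sum is finite, so the same bound holds with $\varphi$ in place of $\varphi_\xi$. Sample $x_1,\dots,x_M$ independently from $\nu_k$. By \eqref{nu}, if $k$ is large then some outcome satisfies
$$\sum_{i\ne j}\varphi(x_j^{-1}x_i)\le\tfrac12\delta\varphi(e).$$
Fix these $x_i$. By \eqref{peak}, the operator $V=UP_n/\|UP_n\|$ has the required properties for all large $n$.
\end{proof}

\begin{prop}\label{gap}
If $G$ is nonamenable and $M\ge2$, there is $0\le f_M\in L^1(G)$ with $W_2(f_M)\le3$ and $N_2(f_M)^2\ge\log M$.
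\end{prop}

\begin{proof}
Apply Proposition \ref{bottle} with $\delta=M^{-4}$ and put
$$T=\lambda(f_M)=\sum_{i=1}^M i^{-1/2}\lambda(x_i)V .$$
Since $|Tg|\le T|g|$, we need only consider $g\ge0$ with $\|g\|\le1$. Put $\zeta=Vg$ and $\zeta_i=\lambda(x_i)\zeta$. These functions are nonnegative, so $\|Tg\|^2\ge\|\zeta\|^2\sum_{i\le M}1/i$. As $\|V\|=1$, this gives $\|T\|^2\ge\log M$.

Partition $G$ into measurable sets $E_1,\dots,E_M$ such that $\zeta_i=\max_j\zeta_j$ on $E_i$. Then $\zeta_j\le\sqrt{\zeta_i\zeta_j}$ on $E_i$. Hence $Tg\le F_1+F_2$, where
$$F_1=\sum_i i^{-1/2}\zeta_i\chi_{E_i},\qquad F_2=\sum_{i\ne j}\sqrt{\zeta_i\zeta_j}.$$
We have $\|F_2\|\le M^2\sqrt\delta=1$. Each $\zeta_i$ has the same distribution as $\zeta$, so
$$|\{F_1>t\}|\le\sum_{i\ge1}|\{\zeta^2/t^2>i\}|\le\|\zeta\|^2/t^2\le t^{-2}.$$
Thus $|\{Tg>2t\}|\le2t^{-2}$, and $W_2(T)\le2\sqrt2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
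Apply Lemma \ref{glue} to the operators $\lambda(f_M)$, and let $f$ be the sum of the nonnegative kernels of the $T_j$. By monotone convergence, $Tg=f*g$ for $g\ge0$, and hence for all $g\in L^2$. Since $f*\chi_K$ is finite almost everywhere for every compact $K$, the function $f$ is locally integrable.
\end{proof}

\section{Rudin--Shapiro sums}\label{RS}

In this section and the next, $p\ne2$ and $r=\min(p,p')\in(1,2)$.

\subsection{The upper bound}
For a string $\eps\in\{0,1\}^m$ let
$$s(\eps)=(-1)^{\eps_1\eps_2+\dots+\eps_{m-1}\eps_m}.$$
For arbitrary $y_1,\dots,y_m\in G$, repetitions allowed, the Rudin--Shapiro measure is
$$\rho(y_1,\dots,y_m)=\sum_{\eps\in\{0,1\}^m}s(\eps)\,\delta_{y_1^{\eps_1}\cdots y_m^{\eps_m}}.$$
Writing $\|\cdot\|_1$ for total variation, we have
\begin{equation}\label{rs}
\|\rho\|_1\le2^m,\qquad N_2(\rho)\le\sqrt2\cdot2^{m/2}.
\end{equation}
The first bound is clear. The second follows from the factorization
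$$\lambda(\rho)=\begin{pmatrix}I&I\end{pmatrix}D_1\mathsf HD_2\cdots\mathsf HD_m\begin{pmatrix}I\\I\end{pmatrix},$$
where $D_i=\operatorname{diag}(I,\lambda(y_i))$ is unitary and $\mathsf H=\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ has norm $\sqrt2$.

Call a sequence $\sigma_1,\dots,\sigma_n$ of finitely supported measures \emph{admissible} if, for some $d\ge2$ and all $k$,
\begin{equation}\label{adm}
\|\sigma_k\|_1\le d^{k/r'},\qquad N_2(\sigma_k)\le\sqrt2\,d^{-k(1/r-1/2)}.
\end{equation}

\begin{lemma}\label{upper}
If $\sigma_1,\dots,\sigma_n$ is admissible and $\mu=\sum_k\sigma_k$, then $N_2(\mu)\le C_p$ and $W_p(\mu)\le C_pn^{1/p'}$. The constant does not depend on $d$ or $n$.
\end{lemma}

\begin{proof}
The first bound follows by summing a geometric series. For the second, put $(p_0,p_1,b)=(1,2,d)$ if $p<2$, and $(p_0,p_1,b)=(2,\infty,1/d)$ if $p>2$. Define $\theta$ by $1/p=(1-\theta)/p_0+\theta/p_1$, and let $t_k=b^{-k/2}$. In both cases \eqref{adm} gives
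\begin{equation}\label{ends}
N_{p_0}(\sigma_k)\le\sqrt2\,t_k^{-\theta},\qquad N_{p_1}(\sigma_k)\le\sqrt2\,t_k^{1-\theta}.
\end{equation}
Let
$$\Phi_g(t)=t^{-\theta}\inf\{\|g_0\|_{p_0}+t\|g_1\|_{p_1}:g=g_0+g_1\}.$$
The identity $(L^{p_0},L^{p_1})_{\theta,q}=L^{p,q}$ \cite[Theorem 5.3.1]{BL} gives
$$\|g\|_{p,\infty}\asymp\sup_t\Phi_g(t),\qquad\|g\|_p^p\asymp\int_0^\infty\Phi_g(t)^p\,\frac{dt}t,$$
with constants depending only on $p$. By \eqref{ends}, $\Phi_{\sigma_k*g}(t)\le\sqrt2\,\Phi_g(tt_k)$. The intervals $[tt_k,\sqrt2\,tt_k)$ are disjoint, and $\Phi_g\ge\Phi_g(tt_k)/\sqrt2$ on the $k$th one. So H\"older's inequality yields, for every $t>0$,
$$\Phi_{\mu*g}(t)\le\sqrt2\,n^{1/p'}\Big(\sum_k\Phi_g(tt_k)^p\Big)^{1/p}\le C_pn^{1/p'}\|g\|_p.\qedhere$$
\end{proof}

\subsection{Reduction to a lower bound}
Write $\ell^r(G)$ for the space defined by counting measure.

\begin{prop}\label{lower}
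For every infinite $G$ and every $n$ there is an admissible sequence $\sigma_1,\dots,\sigma_n$ such that convolution by $\mu=\sum_k\sigma_k$ has norm at least $n/32$ on $\ell^r(G)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{C}, assuming Proposition \ref{lower}]
Let $g$ be finitely supported. Choose a compact neighbourhood $O$ of $e$ such that the sets $xO$, for $x\in\operatorname{supp}g\cup\operatorname{supp}(\mu*g)$, are disjoint. The operator $\lambda(\mu)$ maps $\sum_xg(x)\chi_{xO}$ to $\sum_x(\mu*g)(x)\chi_{xO}$. It follows that $N_r(\mu)\ge n/32$.

If $p=r$, take $\mu_n=\mu$. If $p=r'$, take $\mu_n$ to be the image of $\mu$ under $x\mapsto x^{-1}$. This transposes the operators, so it preserves admissibility and gives $N_p(\mu_n)=N_r(\mu)$. Now Lemma \ref{upper} proves \eqref{main}.

Lemma \ref{glue}, applied to $S_n=\lambda(\mu_n)$, gives the required operator. It is bounded on $L^2$ because $N_2(T_j)\le32C_p4^j/n_j\le32C_p2^{-j}$.
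\end{proof}

\subsection{Groups with large abelian subgroups}\label{abelian}
We first prove Proposition \ref{lower} when there is no finite bound on the orders of the abelian subgroups of $G$. This includes all infinite abelian groups.

Let $m=\sum_{k\le n}(k+1)$. In an abelian subgroup with more than $3^m$ elements, choose $x_1,\dots,x_m$ successively so that $x_j$ is not of the form $\prod_{i<j}x_i^{\eps_i}$ with $\eps_i\in\{0,\pm1\}$. Then the $2^m$ subset products are distinct.

Split these elements into blocks $(y_{k0},y_{k1},\dots,y_{kk})$, $1\le k\le n$, and put
$$\rho_k=\delta_{y_{k0}}*\rho(y_{k1},\dots,y_{kk}).$$
For $J\subset\{1,\dots,n\}$, let $\rho_J$ be the convolution product of the $\rho_k$ with $k\in J$, where $\rho_\emptyset=\delta_e$. Let $d_J=\prod_{k\in J}2^k$. The function $\rho_J$ takes values $\pm1$ on exactly $d_J$ points and vanishes elsewhere. Because of the factors $y_{k0}$, different sets $J$ give disjoint supports.

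For complex numbers $z_1,\dots,z_n$ of modulus one, write $z_J=\prod_{k\in J}z_k$ and set
$$\sigma_k=z_k2^{-k/r}\rho_k,\qquad g=\sum_Jz_Jd_J^{-1/r}\rho_J,\qquad h=\sum_Jz_Jd_J^{-1/r'}\rho_J .$$
By \eqref{rs}, the sequence $(\sigma_k)$ is admissible with $d=2$. For counting measure, $\|g\|_r=2^{n/r}$ and $\|h\|_{r'}=2^{n/r'}$.

Now let the $z_k$ be independent and uniform on the circle. The mean of $z_kz_J\overline{z_K}$ is $1$ if $k\notin J$ and $K=J\cup\{k\}$, and is $0$ otherwise. Therefore
$$\E\,\langle\mu*g,h\rangle=\sum_{k=1}^n\ \sum_{J\not\ni k}d_{J\cup\{k\}}^{-1}\langle\rho_{J\cup\{k\}},\rho_{J\cup\{k\}}\rangle=n2^{n-1}.$$
So for some choice of the $z_k$, convolution by $\mu$ has norm at least $n/2$ on $\ell^r(G)$. Note that $\mu$ is supported on fewer than $2^{n+1}$ points.\qed

\section{Groups whose abelian subgroups have bounded order}

It remains to prove Proposition \ref{lower} when $G$ is infinite and all its abelian subgroups have order at most some integer $b$. Tarski monsters are examples. The topology of $G$ plays no role in this section.

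\begin{lemma}\label{section}
Such a group $G$ has a subgroup with an infinite quotient $H$ in which the centralizers of nontrivial elements have uniformly bounded order.
\end{lemma}

\begin{proof}
In a finite group of prime power order, a maximal abelian normal subgroup is its own centralizer. So subgroups of $G$ of prime power order have at most $b\cdot b!$ elements. Only primes at most $b$ occur. By Sylow's theorem, every finite subgroup of $G$ has order at most $\kappa=(b\cdot b!)^b$.

Among the abelian subgroups with infinite centralizer, choose one, $Z$, of maximal order. Put $H_0=C_G(Z)$ and $H=H_0/Z$. If $x\in H_0\setminus Z$, then $C_{H_0}(x)=C_G(\langle Z,x\rangle)$ is finite by maximality, so it has order at most $\kappa$. The set $\{y\in H_0:y^{-1}xy\in xZ\}$ is a union of at most $|Z|$ cosets of $C_{H_0}(x)$. Hence $|C_H(xZ)|\le\kappa$.
\end{proof}

\subsection{Almost free cubes}
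Given group elements $y_1,\dots,y_R$, put $\Omega=\{0,1\}^R$ and $\pi(\eps)=y_1^{\eps_1}\cdots y_R^{\eps_R}$. For $\omega=(\omega_1,\dots,\omega_k)\in\Omega^k$ put $\pi(\omega)=\pi(\omega_1)\cdots\pi(\omega_k)$.

\begin{lemma}\label{cube}
Let $H$ be an infinite group in which the centralizer of every nontrivial element has order at most $\kappa$. Let $L\ge1$ and $\eta>0$. For arbitrarily large $R$ there are $y_1,\dots,y_R\in H$ with the following property. For each $1\le k\le L$, the map $\pi$ is injective on a set $\mathcal G_k\subset\Omega^k$ with $|\mathcal G_k|\ge(1-\eta)|\Omega|^k$.
\end{lemma}

\begin{proof}
\emph{The words.}
Let $\ell$ be a large even integer, $m=2^{3\ell/2}$ and $R=m(\ell+2)$. Take distinct variables $a_i,c_i,z_i,b_{i1},\dots,b_{i\ell}$ for $1\le i\le m$. Let $(y_1,\dots,y_R)$ be the concatenation, for $i=1,\dots,m$, of the lists
$$(a_iz_i,\ b_{i1},\dots,b_{i\ell},\ z_i^{-1}c_i).$$
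We will substitute random elements of $H$ for the variables.

View $\omega\in\Omega^k$ as an array of cells with $k$ rows and $m$ columns. A cell in column $i$ holds a triple $(\alpha,\eps,\beta)\in\{0,1\}\times\{0,1\}^\ell\times\{0,1\}$, and represents the word
$$(a_iz_i)^\alpha\,b_{i1}^{\eps_1}\cdots b_{i\ell}^{\eps_\ell}\,(z_i^{-1}c_i)^\beta .$$
Call the cell \emph{plain} if $\alpha=\beta=0$. Call it \emph{short} if $\alpha=\beta=1$ and $\eps=0$; in that case we write its word as $a_ic_i$. Thus $z_i$ occurs in the word of a cell exactly when the cell is neither plain nor short. Let $w_\omega$ be the concatenation of the cell words, row by row, with no further cancellation. It represents $\pi(\omega)$.

Call column $i$ a \emph{marker for row $j$} if its cell in row $j$ is short and all its other cells are plain. Then $a_i$ occurs exactly once in $w_\omega$, and $z_i$ does not occur. Let $\mathcal G_k$ be the set of arrays such that
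\begin{enumerate}
\item[(G1)] no column contains two short cells;
\item[(G2)] every row has a marker $i\le m/2$ and a marker $i>m/2$.
\end{enumerate}
The proportion of arrays violating (G1) is at most $mL^24^{-\ell}$. The proportion violating (G2) is at most $2L(1-2^{-\ell}4^{-L})^{m/2}$. Both tend to $0$ as $\ell\to\infty$. Fix $\ell$ so large that their sum is at most $\eta$.

For each $\omega\in\mathcal G_k$ choose two markers per row as in (G2). Call the corresponding $2k$ variables $a_i$ the \emph{cutting letters} of $\omega$. Removing them cuts $w_\omega$ into $2k+1$ \emph{pieces}. Each piece either lies within one row, or runs from the second half of a row into the first half of the next. Hence
\begin{equation}\label{piece}
\text{each piece meets at most one cell of each column.}
\end{equation}

\emph{Random substitution.}
Choose finite sets $Q_t\subset H$ with $|Q_t|\to\infty$. Substitute independent uniform elements of $Q_t$ for all variables. For words $v,w$, write $v\sim w$ if $\PP(v=w)$ does not tend to $0$ as $t\to\infty$. We will not use any transitivity of this relation. There are finitely many pairs of arrays, so by the union bound it suffices to prove
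\begin{equation}\label{goal}
\omega,\omega'\in\mathcal G_k,\quad w_\omega\sim w_{\omega'}\quad\Longrightarrow\quad\omega=\omega'.
\end{equation}
We use four observations.

(a) \emph{If a variable occurs exactly once in $v$ and does not occur in $w$, then $v\not\sim w$.} Given the other variables, at most one value of this variable solves $v=w$.

(b) \emph{If $v_0xv_1\sim w_0xw_1$ and the variable $x$ occurs in none of $v_0,v_1,w_0,w_1$, then $v_0\sim w_0$ and $v_1\sim w_1$.} The equation reads $x^{-1}(w_0^{-1}v_0)x=w_1v_1^{-1}$. Fix the other variables. If $v_0\ne w_0$, there are at most $\kappa$ solutions $x$. If $v_0=w_0$, the equation forces $v_1=w_1$. So outside an event of probability at most $\kappa/|Q_t|$, the equation implies both $v_0=w_0$ and $v_1=w_1$.

(c) \emph{Suppose that $v\sim w$, and that each of several variables occurs exactly once in $v$ and exactly once in $w$, with exponent $1$. Then these variables occur in the same order in both words, and the corresponding pieces left by removing them are related by $\sim$.} If two of them occurred in opposite orders, then applying (b) at one would contradict (a) for the other. The assertion about pieces follows by repeated use of (b).

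(d) \emph{If $\omega'\in\mathcal G_k$, and $z_i$ occurs in $w_{\omega'}$ but not in a word $v$, then $v\not\sim w_{\omega'}$.} Let $\tilde w$ be $w_{\omega'}$ with $z_i$ replaced by a new independent variable $\tilde z$. Conditioning on all other variables and applying the Cauchy--Schwarz inequality gives
$$\PP(v=w_{\omega'})^2\le\PP(w_{\omega'}=v=\tilde w)\le\PP(w_{\omega'}=\tilde w).$$
Suppose $w_{\omega'}\sim\tilde w$. Apply (c) to the cutting letters of $\omega'$, and consider a piece in which $z_i$ occurs. By \eqref{piece}, all its occurrences in this piece lie in one cell. Cancelling common factors on the left and right, we obtain
$$z_i\sim\tilde z\qquad\text{or}\qquad z_iuz_i^{-1}\sim\tilde zu\tilde z^{-1},$$
where $u$ is a nonempty product of distinct variables $b_{is}$. The first relation contradicts (a). The second equation requires either $u=e$, or $u\ne e$ and $\tilde z^{-1}z_i\in C_H(u)$. So its probability is at most $(1+\kappa)/|Q_t|$, again a contradiction. This proves (d).

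\emph{Proof of \eqref{goal}.}
Let $i$ be a marker of $\omega$. By (a), the variable $a_i$ occurs in $w_{\omega'}$. By (d), the variable $z_i$ does not. So every cell in column $i$ of $\omega'$ is plain or short, and at least one is short. By (G1), exactly one is short. Thus $i$ is also a marker of $\omega'$.

It follows that each cutting letter of $\omega$ occurs exactly once in $w_{\omega'}$. By (c) they occur there in the same order. In this order, their columns alternate between the first and second halves. Each of the $k-1$ passages from the second half to the first forces a move to a later row of $\omega'$. Since $\omega'$ has only $k$ rows, every cutting letter lies in the same row in both arrays.

Cut both words at these letters. Corresponding pieces occupy the same positions in the two arrays, and they are related by $\sim$. The cells containing the cutting letters are short in both arrays. Suppose the arrays differ in some other cell, lying in column $i$. Then one of $a_i,b_{i1},\dots,b_{i\ell},c_i$ occurs in this cell for just one of the two arrays. By \eqref{piece}, it occurs exactly once in one piece and not in the corresponding piece. This contradicts (a), so $\omega=\omega'$.
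\end{proof}

\subsection{End of the proof of Proposition \ref{lower}}
Apply Lemma \ref{cube} to the group $H$ of Lemma \ref{section}, with $L=2n$ and $\eta=1/20$. Take $R$ so large that $d=2^R$ satisfies
\begin{equation}\label{large}
\max\big(d^{-1/r'},\ \sqrt2\,d^{-(1/r-1/2)}\big)\le\frac1{40n}.
\end{equation}
Lift $y_1,\dots,y_R$ to $G$. The map $\pi$ remains injective on each $\mathcal G_k$. Regard elements of $\Omega^k$ as strings of $kR$ bits, and put
$$\sigma_k=d^{-k/r}\sum_{\omega\in\Omega^k}s(\omega)\delta_{\pi(\omega)},\qquad e_k=\sum_{\omega\in\mathcal G_k}s(\omega)\delta_{\pi(\omega)} .$$
The first sum is the Rudin--Shapiro measure of the list $y_1,\dots,y_R$ repeated $k$ times. So \eqref{rs} gives \eqref{adm}, both for Haar measure and for counting measure. We use counting measure for the rest of the proof.

The function $e_k$ takes values in $\{0,\pm1\}$ and is supported on at most $d^k$ points. Define
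$$g_l=d^{-l/r}e_l,\qquad h_j=d^{-j/r'}e_j,\qquad g=\sum_{l=1}^ng_l,\qquad h=\sum_{j=1}^{2n}h_j .$$
Since $d^{1/r}\ge d^{1/r'}\ge2$, we have $|g|\le2\max_l|g_l|$ and $|h|\le2\max_j|h_j|$ pointwise. Hence
\begin{equation}\label{norms}
\|g\|_r\|h\|_{r'}\le2n^{1/r}\cdot2(2n)^{1/r'}\le8n .
\end{equation}

Fix $k,l\le n$, and let $\omega\in\Omega^k$ and $\tau\in\Omega^l$ be independent and uniform. Then
$$\langle\sigma_k*g_l,h_{k+l}\rangle=\E\big[s(\omega)s(\tau)\chi_{\mathcal G_l}(\tau)\,e_{k+l}(\pi(\omega\tau))\big].$$
The integrand is bounded by $1$ in absolute value. With probability at least $1-2\eta$ we have $\tau\in\mathcal G_l$ and $\omega\tau\in\mathcal G_{k+l}$, and then the integrand equals $s(\omega)s(\tau)s(\omega\tau)$. This last product is $-1$ if the last bit of $\omega$ and the first bit of $\tau$ are both $1$, and is $1$ otherwise. Its mean is $1/2$. Thus
$$\langle\sigma_k*g_l,h_{k+l}\rangle\ge\tfrac12-4\eta=\tfrac3{10}.$$

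For $j>k+l$ we have
$$|\langle\sigma_k*g_l,h_j\rangle|\le\|\sigma_k\|_1\|g_l\|_1\|h_j\|_\infty\le d^{-(j-k-l)/r'}.$$
For $j<k+l$ we have
$$|\langle\sigma_k*g_l,h_j\rangle|\le N_2(\sigma_k)\|g_l\|_2\|h_j\|_2\le\sqrt2\,d^{-(k+l-j)(1/r-1/2)}.$$
By \eqref{large}, these terms contribute at most $1/20$ in total. So $\langle\sigma_k*g_l,h\rangle\ge1/4$ for all $k,l\le n$, and $\langle\mu*g,h\rangle\ge n^2/4$. By \eqref{norms}, convolution by $\mu$ has norm at least $n/32$ on $\ell^r(G)$.

This proves Proposition \ref{lower}, and completes the proofs of Theorems \ref{C} and \ref{A}.\qed

\section{Two consequences}\label{last}

On a discrete amenable group, the norm of a symmetric probability measure can be computed on indicator functions \cite[Section 1]{PS}. This characterizes amenability, even if a constant factor is allowed.

\begin{cor}
A discrete group $G$ is amenable if and only if there is $c>0$ such that every finitely supported symmetric probability measure $\mu$ satisfies
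$$\sup_{E,F}\frac{\langle\mu*\chi_E,\chi_F\rangle}{\sqrt{|E|\,|F|}}\ge c\,N_2(\mu),$$
where $E$ and $F$ range over nonempty finite sets.
\end{cor}

\begin{proof}
If $G$ is amenable, F{\o}lner sets give $c=1$. Conversely, both sides are homogeneous and $\ell^1$-continuous in $\mu$, so the inequality extends to all symmetric $0\le\mu\in\ell^1(G)$. Its left side is at most $2W_2(\mu)$. If $G$ is nonamenable, let $T=\lambda(f_M)$ be as in Proposition \ref{gap}. Then $TT^*$ has a symmetric nonnegative $\ell^1$ kernel, and
$$\frac{W_2(TT^*)}{N_2(TT^*)}\le\frac{3N_2(T)}{N_2(T)^2}\le\frac3{\sqrt{\log M}}.$$
So no $c>0$ works.
\end{proof}

On abelian groups, the gap in Theorem \ref{C} is as large as possible in terms of the size of the support.

\begin{cor}
Let $G$ be an infinite locally compact abelian group, and let $1<p<\infty$, $p\ne2$. For $M\ge2$,
$$\sup\Big\{\frac{N_p(\mu)}{W_p(\mu)}:\ 1\le\#\operatorname{supp}\mu\le M\Big\}\asymp(\log M)^{1/p},$$
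with constants depending only on $p$.
\end{cor}

\begin{proof}
The measures of Section \ref{abelian} have fewer than $2^{n+1}$ atoms and ratio at least $c_pn^{1/p}$. Together with $N_p\ge W_p$, this gives the lower bound.

For the upper bound, suppose $W_p(\mu)=1$. Testing on indicators of small neighbourhoods of $e$ shows that every atom of $\mu$ has modulus at most $1$. Given $g\in L^p$ and $t>0$, split $g$ at the heights $t/(2M)$ and $Mt$. The image of the lowest part is bounded by $t/2$. The image of the highest part is supported on a set of measure at most $M|\{|g|>Mt\}|$. Applying the weak type bound to the middle part gives
$$|\{|\mu*g|>t\}|\le\Big(\frac2t\Big)^p\int_{\{t/(2M)<|g|\le Mt\}}|g|^p+M\,|\{|g|>Mt\}| .$$
Integrating against $pt^{p-1}\,dt$, we obtain
$$\|\mu*g\|_p^p\le\big(p\,2^p\log(2M^2)+M^{1-p}\big)\|g\|_p^p.\qedhere$$
\end{proof}

\end{document}
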